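\documentclass[10pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bt}{b^{(2)}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Nov}{Nov}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\begin{center}
{\LARGE\bfseries\sffamily A higher-dimensional Kesten criterion and\\[.3em]
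periodic hyperbolic manifolds of half dimension}\\[1.5em]
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{quote}
\noindent\small\textbf{Abstract.} The criteria of Kesten and Brooks say that passing to a normal subgroup causes no loss of growth exactly when the quotient is amenable. We determine how small the rational cohomological dimension of such a subgroup can be. For a virtually RFRS group $G$ of type FP, for instance a cubulated hyperbolic group, the minimum is the largest degree $m$ in which a subgroup of $G$ has a non-zero $L^2$-Betti number. A subgroup of finite index maps onto $\Z^{\cd G-m}$ with kernel of dimension $m$, and all subgroups of smaller dimension have a uniform spectral gap. As an application, a cubulated convex cocompact Kleinian group with exponent of convergence $\delta$ has a normal subgroup with the same exponent and of dimension at most $\lceil\delta/2\rceil$. In particular, every closed arithmetic hyperbolic $n$-manifold of simplest type virtually has a $\Z^{\lceil n/2\rceil}$-cover of rational cohomological dimension $\lfloor n/2\rfloor$, and this is optimal.

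\medskip
\noindent\textbf{Keywords.} Amenability, Exponent of convergence, Periodic manifold, $L^2$-Betti number, Special cube complex\\
\textbf{MSC 2020.} 20F65, 20J05, 30F40, 43A07
\end{quote}

\section{Introduction and statement of main results}

Two classical theorems recognise amenability by the absence of a loss of growth. Kesten \cite{Kesten} proved that a symmetric, irreducible random walk on a group has spectral radius $1$ if and only if the group is amenable. Brooks \cite{Brooks} proved, for a class of Kleinian groups $G$, that a normal subgroup $N$ has the same exponent of convergence $\delta$ as $G$ if and only if $G/N$ is amenable. Stadlbauer \cite{Stadlbauer} obtained statements of both kinds from one criterion for the Gurevi\v{c} pressure of group extensions of topological Markov chains. It is now known that an arbitrary subgroup $H$ of a convex cocompact group $G$ satisfies $\delta(H)=\delta(G)$ if and only if $H$ is co-amenable in $G$ (\cite{CDS}, see also \cite{Roblin,CDST}).

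These criteria speak about the quotient. They do not say what the subgroup itself can look like, that is, how much topology the periodic manifold $\H^n/N$ has to retain if the exponent is not to drop. We measure this by the cohomological dimension over $\Q$, denoted throughout by $\cd$. In dimension three, very little has to be retained: by the virtual fibring theorem \cite{Agol1,Agol2}, every cocompact lattice has a free normal subgroup of exponent $2$. In contrast, Bowen \cite{Bowen} showed for even $n$ that the exponents of finitely generated Kleinian groups in $\H^n$ with $\cd<n/2$ are bounded away from $n-1$. His obstruction is the $L^2$-Betti number of a lattice in the middle degree. The purpose of this paper is to show that, for a large class of groups, $L^2$-Betti numbers are the only obstruction.

For a group $G$, set
\[ m(G):=\sup\{j : \bt_j(L)\neq0 \hbox{ for some subgroup } L\le G\}. \]
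Assume that $G$ is of type FP over $\Q$ and virtually RFRS in the sense of Agol \cite{Agol1}. This includes all right-angled Artin groups and all cubulated hyperbolic groups \cite{Agol2}. Our first main result, Theorem \ref{thm:kesten}, states that
\[ \min\{\cd N : N\lhd G,\ G/N \hbox{ amenable}\}=m(G). \]
More precisely, a subgroup of finite index maps onto $\Z^{\cd G-m(G)}$ with kernel of dimension $m(G)$. On the other hand, the spectral radius of the random walk on $H\backslash G$ is bounded away from $1$, uniformly over all subgroups with $\cd H<m(G)$. For the fundamental group of a compact special cube complex, Theorem \ref{thm:special} shows in addition that $m(G)$ is already determined by the convex subgroups of infinite index.

Our second main result, Theorem \ref{thm:kleinian}, concerns a cubulated convex cocompact Kleinian group $G$ in any dimension. Kapovich's inequality \cite{Kapovich} gives $\cd G\le\delta(G)+1$, with equality for lattices. We show that a virtually abelian cover halves this bound: there is $N\lhd G$ with
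\[ \delta(N)=\delta(G) \quad\hbox{and}\quad \cd N\le\lceil\delta(G)/2\rceil . \]
Hence every closed arithmetic hyperbolic $n$-manifold of simplest type has a finite cover with a $\Z^{\lceil n/2\rceil}$-cover of cohomological dimension $\lfloor n/2\rfloor$, and no cover of smaller cohomological dimension has an exponent close to $n-1$ (Theorem \ref{thm:lattice}). We also obtain, for every $n$, convex cocompact groups in $\H^n$ with $\cd=\lfloor n/2\rfloor$ whose limit sets have Hausdorff dimension arbitrarily close to $n-1$. So the bound $n/2$ in Bowen's theorem is sharp in every even dimension. The result may be seen as a real hyperbolic counterpart of the theorem of Andreotti and Frankel \cite{AF}, by which a complex submanifold of an abelian variety has an abelian cover with the homotopy type of a complex of half its real dimension.

The closest earlier results lower the dimension by one. Building on Kielak's fibring theorem \cite{Kielak} and on work of Kielak and Linton \cite{KL}, Fisher \cite{Fisher} proved that an RFRS group of type FP and dimension $d$ virtually maps onto $\Z$ with kernel of dimension $d-1$ if and only if $\bt_d=0$ (see also \cite{FK}). For cusped arithmetic lattices of simplest type in $\H^n$, $n\geq 3$, this reaches dimension $n-2$. There are two obstacles to repeating this step. The first is that the kernel is in general not of type FP. We replace FP by a finiteness condition in high degrees only, which turns out to be inherited by the kernel. The second is that the kernel is geometrically infinite, so that the usual geometric estimates say nothing about its $L^2$-Betti numbers. We therefore prove a version of Kielak's theorem with prescribed characters and apply it to intersection numbers with hyperplanes, whose common kernel is exhausted by convex subgroups.

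\section{Towers and division rings}\label{sec:prelim}

All modules are vector spaces over $\Q$, and type FP is meant over $\Q$. We will use the following facts (see \cite{Bieri}). The dimension $\cd$ does not increase on passing to a subgroup. Both $\cd$ and type FP are preserved on passing to a subgroup of finite index. If $H/N\cong\Z^r$, then $\cd H\le\cd N+r$. The cohomology of a group of type FP commutes with direct limits of modules.

A \emph{tower} for a group $G$ is a sequence $G=G_0\ge G_1\ge\cdots$ of subgroups of finite index, together with epimorphisms $\phi_i:G_i\to\Z$, such that
\[ K_i:=\ker\phi_i\le G_{i+1} \hbox{ for all } i, \qquad \textstyle\bigcap_iG_i=\{1\}, \]
and infinitely many $G_i$ are normal in $G$. Recall that $G$ is \emph{RFRS} if it has a descending sequence $G=G'_0\geq G'_1\geq\cdots$ of normal subgroups of finite index, with trivial intersection, such that $G'_{i+1}$ contains the kernel of $G'_i\to H_1(G'_i;\Q)$. If $G$ is infinite and finitely generated, the Smith normal form refines such a sequence to a tower.

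Until the end of Section \ref{sec:drop} we fix a group $G$ with a tower. A non-trivial subgroup lies in some $G_i$ but not in $G_{i+1}$, and then $\phi_i$ does not vanish on it. So $G$ is locally indicable and satisfies the strong Atiyah conjecture \cite{JL}. This means that the division closure $\cD(G)$ of $\Q G$ in the algebra of operators affiliated with the group von Neumann algebra is a division ring. For $H\le G$, let $\cD(H)$ be the division subring generated by $\Q H$. We need two of its properties (see \cite[Chapter 10]{Lueck} and \cite{Kielak}):
\begin{equation}\label{eq:linnell}
\bt_j(H)=\dim_{\cD(H)}H_j(H;\cD(H)), \qquad \hbox{and the sum } \sum_{Hg\in H\backslash G}\cD(H)g \hbox{ is direct.}
\end{equation}
In particular, $\cD(H)\cap\Q G=\Q H$.

By a \emph{character} of $H\le G$ we mean a homomorphism $\psi:H\to\Q$ with cyclic image. Assume that $\psi\ne0$, let $K=\ker\psi$, and let $\psi(t)$ be the positive generator of the image. By (\ref{eq:linnell}), $\cD(K)$ and $t^{\pm1}$ generate a skew Laurent polynomial ring $\cD(K)[t^{\pm1}]$. This is an Ore domain with field of fractions $\cD(H)$, so $\cD(H)$ embeds in the skew field of Laurent series $\cD(K)((t))$. That is, each $x\in\cD(H)$ has an \emph{expansion}
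\[ x=\sum_{a\ge a_0}x_at^a,\qquad x_a\in\cD(K). \]
If $x_{a_0}\neq0$, we call it the \emph{lowest coefficient} and set $v_\psi(x):=a_0\psi(t)$. With $v_\psi(0):=\infty$, this is a valuation. The \emph{Novikov ring} is $\Nov(H,\psi):=\Q K((t))$, and we set
\[ \cD_\psi(H):=\cD(H)\cap\Nov(H,\psi). \]
This subring of $\cD(H)$ is closed with respect to $v_\psi$ and does not change if $\psi$ is multiplied by a positive number. For $\psi=0$ we put $\Nov(H,0)=\cD_0(H)=\Q H$, and $v_0(x)=0$ for $x\neq0$. If $L\le H$, the expansions with respect to $\psi$ and $\psi|_L$ agree on $\Q L$, and hence on $\cD(L)$. So $v_\psi$ restricts to $v_{\psi|_L}$, and
\begin{equation}\label{eq:restrict}
\cD(L)\cap\cD_\psi(H)=\cD_{\psi|_L}(L).
\end{equation}

Our characters will only be defined on subgroups of finite index. Let $H$ have finite index in $U\le G$ and let $T$ be a set of representatives of $H\backslash U$. Then $\cD(U)=\bigoplus_{g\in T}\cD(H)g$. Indeed, for normal $H$ the right hand side is a domain of finite dimension over $\cD(H)$ and hence a division ring, and the general case follows by passing to the normal core. Let $\pi_H:\cD(U)\to\cD(H)$ be the projection to the summand of the trivial coset. Right multiplication on $\cD(U)$ gives a ring homomorphism
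\[ \mu:\cD(U)\to M_T(\cD(H)),\qquad \mu(x)_{g,g'}=\pi_H(gxg'^{-1}). \]
For a character $\psi$ of $H$, define
\[ \cR_\psi(U):=\mu^{-1}\big(M_T(\cD_\psi(H))\big)=\{x\in\cD(U):\pi_H(gxg')\in\cD_\psi(H)\hbox{ for all } g,g'\in U\}. \]
This is a subring containing $\Q U$. If $N\le U$, then $\pi_H$ restricts to $\pi_{N\cap H}$ on $\cD(N)$, so (\ref{eq:restrict}) implies
\begin{equation}\label{eq:restrict2}
\cD(N)\cap\cR_\psi(U)\subset\cR_{\psi|_{N\cap H}}(N).
\end{equation}
Finally, we record a standard consequence of (\ref{eq:linnell}).

\begin{lemma}\label{lem:up}
Let $K\lhd H\le G$ with $H/K\cong\Z^r$. If $\bt_j(K)=0$, then $\bt_j(H)=0$.
\end{lemma}

\begin{proof}
By induction we may assume that $r=1$. The ring $A=\cD(K)[t^{\pm1}]$ is the right $\Q H$-module induced from $\cD(K)$, so $H_j(H;A)=H_j(K;\cD(K))=0$. As an Ore localisation, $\cD(H)$ is flat over $A$. Hence $H_j(H;\cD(H))=\cD(H)\otimes_AH_j(H;A)=0$.
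\end{proof}

\section{Expansions along a tower}\label{sec:expansions}

Kielak \cite{Kielak} showed that finitely many elements of $\cD(G)$ can always be expanded in Novikov rings of a subgroup of finite index. For the geometric application we have to know that the character can be taken in the span of the given $\phi_i$, and so we include a proof. The strategy of inverting lowest coefficients further down the tower is Kielak's; see \cite{OS} for a related treatment.

Let $\phi:U\to\Z$ be an epimorphism with kernel $K$, where $U\le G$, and let $\phi(t)=1$. Let $F$ be a ring with $\Q K\subset F\subset\cD(K)$ which is invariant under conjugation by $U$. We call a matrix over $F[t^{\pm1}]$ \emph{positive} if only positive powers of $t$ occur in it. If $p$ is a positive square matrix, then $1-p$ is invertible over $\cD(K)((t))$, and hence over $\cD(U)$. Let $\Rat_\phi(F)\subset\cD(U)$ be the set of all elements
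\[ u(1-p)^{-1}w, \]
where $u$ is a row, $w$ is a column and $p$ is a positive square matrix, all over $F[t^{\pm1}]$. The expansions of these elements have coefficients in $F$.

\begin{lemma}\label{lem:rat}
$\Rat_\phi(F)$ is a ring containing $F[t^{\pm1}]$. If the lowest coefficient of $x\in\Rat_\phi(F)$ is a unit of $F$, then $x^{-1}\in\Rat_\phi(F)$.
\end{lemma}

\begin{proof}
Laurent polynomials are obtained with $p=0$, and sums from block diagonal matrices. To multiply the elements given by $(u_1,p_1,w_1)$ and $(u_2,p_2,w_2)$, first replace the second triple by $(u_2t^k,t^{-k}p_2t^k,t^{-k}w_2)$ with $k$ large, so that $w_1u_2$ is positive. The product is then given by
\[ u=(u_1,0),\qquad p=\begin{pmatrix}p_1&w_1u_2\\0&p_2\end{pmatrix},\qquad w=\begin{pmatrix}0\\w_2\end{pmatrix}. \]
For the second assertion, multiply $x$ by a unit of $F[t^{\pm1}]$ so that $x=1-y$ with $y=u(1-p)^{-1}w$ and $v_\phi(y)>0$. We have $y=q+up^k(1-p)^{-1}p^kw$, where $q=u(1+p+\dots+p^{2k-1})w$. For large $k$, both $up^k$ and $p^kw$ are positive, and therefore so is $q$. Using a block diagonal matrix, we may thus write $y=u'(1-p')^{-1}w'$ with $p'$ and $w'u'$ positive. Then
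\[ x^{-1}=1+u'(1-p'-w'u')^{-1}w'. \qedhere\]
\end{proof}

We now define rings $\cA_i^k\subset\cD(G_i)$ and $\cF_i^k\subset\cD(K_i)$, for all $i$ simultaneously, by recursion on $k$:
\[ \cA_i^0:=\Q G_i,\qquad \cF_i^k:=\{y\in\cD(K_i):gyg^{-1}\in\cA_{i+1}^k\hbox{ for all }g\in G_i\},\qquad \cA_i^{k+1}:=\Rat_{\phi_i}(\cF_i^k). \]
Since $K_i\le G_{i+1}$, we have $\Q K_i\subset\cF_i^k$ and $\cA_i^0\subset\cA_i^1$. By induction, the rings increase with $k$. Set $\cA_i:=\bigcup_k\cA_i^k$.

\begin{lemma}\label{lem:exhaust}
We have $\cA_i=\cD(G_i)$ for all $i$.
\end{lemma}

\begin{proof}
It suffices to show that each non-zero $x\in\cA_i$ is a unit of $\cA_i$. Let $y$ be its lowest coefficient with respect to $\phi_i$. The rings $\cA_{i+1}^k$ are invariant under conjugation by $G_{i+1}$, which has finite index in $G_i$. So if all $G_i$-conjugates of $y$ are units of $\cA_{i+1}$, then $y$ is a unit of $\cF_i^k$ for large $k$, and $x$ is a unit of $\cA_i$ by Lemma \ref{lem:rat}. We apply this observation twice.

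\smallskip\noindent\textsc{Step 1.} For $x\in\Q G_i$ we use induction on the size of the support, for all $i$ simultaneously. The case of one element is clear. Otherwise, choose $l>i$ such that $G_l$ is normal in $G$ and the support of $x$ is not contained in one coset of $G_l$. If the support of $y$ is smaller than that of $x$, the induction hypothesis applies to the conjugates of $y$. If not, then $x=yg$ for some $g\in G_i$. The conjugates of $y$ then lie in $\Q G_{i+1}$, and their supports have the same size and are again not contained in one coset of $G_l$. In particular $i+1<l$, and a second induction on $l-i$ finishes this step.

\smallskip\noindent\textsc{Step 2.} If $x\in\cA_i^{k+1}$, then all conjugates of $y$ are non-zero elements of $\cA_{i+1}^k$. So the assertion follows from Step 1 by induction on $k$.
\end{proof}

\begin{proposition}\label{prop:novikov}
For each finite set $S\subset\cD(G)$ there exist $l\geq 0$ and a character $\psi$ of $G_l$, which is a rational linear combination of the restrictions of $\phi_0,\dots,\phi_{l-1}$, such that $S\subset\cR_\psi(G)\cap\cR_{-\psi}(G)$.
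\end{proposition}

\begin{proof}
Let $\bar\cA_i^k$ denote the rings associated with the tower $(G_i,-\phi_i)$. By Lemma \ref{lem:exhaust}, applied to both towers, it suffices to prove the following by induction on $k$. For all $i$ and all finite sets $S^+\subset\cA_i^k$ and $S^-\subset\bar\cA_i^k$, there is a character $\psi$ of $H:=G_{i+k}$ in the rational span of $\phi_i,\dots,\phi_{i+k-1}$ with $S^\pm\subset\cR_{\pm\psi}(G_i)$.

For $k=0$ take $\psi=0$. For $k>0$, write each element of $S^\pm$ as $u(1-p)^{-1}w$, and let $Y^\pm\subset\cD(K_i)$ be the finite set of coefficients which occur in these matrices. Apply the induction hypothesis to the conjugates of $Y^\pm$ by representatives of $G_{i+1}\backslash G_i$. This gives a character $\psi'$ of $H$ such that all $G_i$-conjugates of $Y^\pm$ lie in $\cR_{\pm\psi'}(G_{i+1})$. We show that
\[ \psi:=\phi_i+\epsilon\psi' \]
has the required property for all sufficiently small rational $\epsilon>0$. Since $-\psi=-\phi_i+\epsilon(-\psi')$, it is enough to consider $S^+$.

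\smallskip\noindent\textsc{Step 1.} Let $y\in Y^+$ and $g,g'\in G_i$, and set $L:=K_i\cap H$. Write $gyg^{-1}=\sum_\gamma z_\gamma\gamma$, where $\gamma$ runs through representatives of $L\backslash K_i$ and $z_\gamma\in\cD(L)$. As $\gamma\in G_{i+1}$, we have $z_\gamma=\pi_H(gyg^{-1}\gamma^{-1})\in\cD_{\psi'}(H)$. On $L$ we have $\psi=\epsilon\psi'$. So (\ref{eq:restrict}) gives $z_\gamma\in\cD_\psi(H)$, and $v_\psi(z_\gamma)=\epsilon v_{\psi'}(z_\gamma)$. Now $\pi_H(gyg')$ is either zero or equal to $z_\gamma\gamma gg'$ for the unique $\gamma$ with $\gamma gg'\in H$. It follows that $y\in\cR_\psi(G_i)$ and that
\begin{equation}\label{eq:valuation}
v_\psi(\pi_H(gyg'))=\phi_i(gg')+\epsilon\,v_{\psi'}(\pi_H(gyg')).
\end{equation}

\noindent\textsc{Step 2.} By Step 1, the entries of $u$, $w$ and $p$ belong to $\cR_\psi(G_i)$. Each entry of $p$ is a finite sum of terms $yt^a$ with $y\in Y^+$, $\phi_i(t)=1$ and $a\ge1$. Let $T$ represent $H\backslash G_i$. By (\ref{eq:valuation}), if $\epsilon$ is small, then
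\[ v_\psi(\mu(x)_{g,g'})\ge\phi_i(g)-\phi_i(g')+s/2 \qquad (g,g'\in T)\]
holds with $s=1$ for all entries $x$ of $p$. By matrix multiplication, it then holds for all entries $x$ of $p^s$ and all $s\ge1$. So $\mu(p)^s\to0$ with respect to $v_\psi$, and $\mu((1-p)^{-1})$ is the limit of $\sum_{a<s}\mu(p)^a$. Since $\cD_\psi(H)$ is closed, the entries of $(1-p)^{-1}$ lie in $\cR_\psi(G_i)$.
\end{proof}

\section{Extensions by abelian groups}\label{sec:drop}

In this section we lower the dimension one step at a time. Fix $m\ge0$. We call a group $N$ \emph{finitary above $m$} if
\[ \varinjlim H^j(N;V_\lambda)=0 \]
for all $j>m$ and all direct systems $(V_\lambda)$ of $\Q N$-modules with $\varinjlim V_\lambda=0$. This is the criterion of Bieri and Eckmann for finiteness properties (see \cite{Bieri}), restricted to high degrees. Groups of type FP satisfy it, but it does not imply finite generation. The first lemma shows that it still reduces the vanishing of $L^2$-Betti numbers to finitely many identities.

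\begin{lemma}\label{lem:finite}
Assume that $N\le G$ has finite dimension, is finitary above $m$, and satisfies $\bt_j(N)=0$ for all $j>m$. Then there is a finite set $S\subset\cD(N)$ such that $H^j(N;W)=0$ for all $j>m$ and all modules $W$ over the ring generated by $\Q N$ and $S$.
\end{lemma}

\begin{proof}
Since $\cd N<\infty$, it suffices to treat a single $j>m$. Let $(C_*,\partial)$ be a free resolution of $\Q$ by left $\Q N$-modules, let $M:=C_j/\partial C_{j+1}$, and let $\iota:M\to C_{j-1}$ be induced by $\partial$. Then
\[ H^j(N;W)=\Hom(M,W)/\iota^*\Hom(C_{j-1},W). \]
The modules $M/M'$, with $M'$ finitely generated, form a direct system with limit zero. So the class of $\mathrm{id}_M$ vanishes in some $H^j(N;M/M')$. As $C_{j-1}$ is free, this gives $h:C_{j-1}\to M$ such that $1-h\iota$ maps $M$ into $M'$.

The kernel of $\cD(N)\otimes_{\Q N}M\to\cD(N)\otimes_{\Q N}C_{j-1}$ is $H_j(N;\cD(N))=0$. So this map of vector spaces has a left inverse $\sigma$. Let $x_1,\dots,x_k$ generate $M'$. Only finitely many basis elements $e$ of $C_{j-1}$ occur in $\iota x_1,\dots,\iota x_k$. Tensor products commute with direct limits, and hence there is a ring $R$, generated by $\Q N$ and a finite set $S\subset\cD(N)$, such that these $\sigma(e)$ lift to $R\otimes_{\Q N}M$ and the equations $\sigma\iota x_a=1\otimes x_a$ hold there. Sending the other basis elements to zero, we obtain a $\Q N$-linear map $\sigma_R:C_{j-1}\to R\otimes_{\Q N}M$ with $\sigma_R\iota x=1\otimes x$ for all $x\in M'$.

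Now let $W$ be an $R$-module, let $c\in\Hom(M,W)$, and let $\tilde c:R\otimes_{\Q N}M\to W$ be its $R$-linear extension. Then
\[ c=ch\iota+c(1-h\iota)=ch\iota+\tilde c\,\sigma_R\,\iota(1-h\iota)=\big(ch+\tilde c\,\sigma_R(1-\iota h)\big)\iota, \]
so $c$ represents zero in $H^j(N;W)$.
\end{proof}

The next lemma uses the exact sequence which also underlies Fisher's theorem \cite{Fisher}. The point for us is that it passes the finiteness condition on to the kernel.

\begin{lemma}\label{lem:drop}
Let $N\le G$ be finitary above $m$, and let $\psi$ be a character of a subgroup $N'$ of finite index in $N$. Assume that $H^j(N;W)=0$ for all $j>m$ and all modules $W$ over $\cR_\psi(N)$ or $\cR_{-\psi}(N)$. Then $K:=\ker\psi$ is finitary above $m$, and $\cd K\le\max\{m,\cd N-1\}$.
\end{lemma}

\begin{proof}
Let $T$ represent $N'\backslash N$. If $W$ is a module over $\Nov(N',\pm\psi)$, then $\mu$ turns $W^T$ into a module over $\cR_{\pm\psi}(N)$, whose underlying $\Q N$-module is $\Coind_{N'}^NW$. By Shapiro's lemma, $H^j(N';W)=0$ for $j>m$. If $\psi=0$, this says that $\cd K\le m$, and we are done.

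Otherwise, choose $t$ as in Section \ref{sec:prelim} and let $V$ be a $\Q K$-module. We identify $\Coind_K^{N'}V$ with the module of all formal sums $\sum_{a\in\Z}t^a\otimes v_a$. Let $V^+$ and $V^-$ be the submodules in which $a$ is bounded from below and from above, respectively. Then $V^\pm$ is a module over $\Nov(N',\pm\psi)$, and
\[ 0\to\Ind_K^{N'}V\to V^+\oplus V^-\to\Coind_K^{N'}V\to0 \]
is exact. For $j>m$, the long exact sequence and Shapiro's lemma give isomorphisms
\[ H^j(K;V)\cong H^{j+1}(N';\Ind_K^{N'}V)\cong H^{j+1}(N;\Ind_K^NV), \]
which are natural in $V$. Since induction commutes with direct limits, both assertions follow.
\end{proof}

Set $B_0:=G$ and $B_l:=K_0\cap\dots\cap K_{l-1}$. Then $B_l\lhd G_l$, and $G_l/B_l$ embeds in $\Z^l$.

\begin{theorem}\label{thm:drop}
Let $G$ be a group of type FP with a tower, and let $0\le m\le d:=\cd G$. Assume that $\bt_j(B_l)=0$ for all $l$ and all $j>m$. Then, for some $l$, there is an epimorphism $G_l\to\Z^{d-m}$ whose kernel contains $B_l$ and has dimension $m$.
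\end{theorem}

\begin{proof}
We show by induction on $a=0,\dots,d-m$ that there are $l$ and characters $\psi_1,\dots,\psi_a$ of $G_l$, vanishing on $B_l$, whose common kernel $N$ is finitary above $m$ and satisfies $\cd N\le d-a$. For $a=0$ take $l=0$.

Assume that this holds for some $a<d-m$. Since $B_l\le N\le G_l$, Lemma \ref{lem:up} gives $\bt_j(N)=0$ for $j>m$. Let $S\subset\cD(N)$ be given by Lemma \ref{lem:finite}. Proposition \ref{prop:novikov}, applied to the tower $(G_i)_{i\ge l}$, yields $l'\ge l$ and a character $\psi_{a+1}$ of $G_{l'}$, vanishing on $B_{l'}$, with $S\subset\cR_{\pm\psi_{a+1}}(G_l)$. Let $\psi$ be its restriction to $N':=N\cap G_{l'}$. By (\ref{eq:restrict2}), we have $S\subset\cR_{\pm\psi}(N)$. So Lemma \ref{lem:drop} applies to $\ker\psi$, which is the common kernel of $\psi_1,\dots,\psi_{a+1}$ in $G_{l'}$. This completes the induction.

For $a=d-m$ we obtain $\cd N\le m$ and $G_l/N\cong\Z^r$ with $r\le d-m$. As $d\le\cd N+r$, both inequalities are equalities.
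\end{proof}

\section{Kesten's theorem for subgroups of bounded dimension}

We now turn to the converse, which requires no tower. The proof is a dimension count on F\o lner sets of the kind introduced by Cheeger and Gromov \cite{CG}. Related isoperimetric inequalities are due to Lyons, Pichot and Vassout \cite{LPV} in degree one, and to Bowen \cite{Bowen}.

\begin{proposition}\label{prop:expansion}
Let $G$ be a countable group with a subgroup $L$ such that $\bt_j(L)>0$, where $j\geq1$. Then there are a finite set $\Sigma\subset G$ and $\eta>0$ such that $|A\Sigma|\ge(1+\eta)|A|$ for all subgroups $H\le G$ with $\cd H<j$ and all finite sets $A\subset H\backslash G$.
\end{proposition}

\begin{proof}
We write $\dim$ for the von Neumann dimension over $L$. Let $(C_*,\partial)$ be a free resolution of $\Q$ over $\Q L$. For a finite set $I$ of basis elements of $C_j$, let $Z\subset\ell^2(L)^I$ be the kernel of $\partial$, and let $B$ be the closure of the set of those elements of $Z$ which are boundaries in $\ell^2(L)\otimes_{\Q L}C_*$. By additivity and cofinality of the dimension (see \cite[Chapter 6]{Lueck}), $\bt_j(L)$ is the supremum over $I$ of $\dim Z-\dim B$. Fix $I$ such that $b:=\dim Z-\dim B>0$. Let $J$ be the closure of $\partial(\ell^2(L)^I)$, and set $r:=\dim J=|I|-\dim Z$. Let $\Sigma$ consist of $1$ and the group elements which occur in $\partial e$ for $e\in I$.

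Set $\Omega:=H\backslash G$. The group $L$ acts on $L\times\Omega$ diagonally from the right, and on the first coordinate from the left. The right orbits are $\{(g,\omega g):g\in L\}$, $\omega\in\Omega$, and they identify $\ell^2(L\times\Omega)$ with a sum of copies of $\ell^2(L)$. For a closed left invariant subspace $V\subset\ell^2(L)^k$, let $V^\Omega\subset\ell^2(L\times\Omega)^k$ be the sum of the corresponding copies of $V$. It is left invariant, and at each point of $L\times\Omega$ the $k$ diagonal entries of its orthogonal projection add up to $\dim V$. Hence
\begin{equation}\label{eq:trace}
\dim\big(V^\Omega\cap\ell^2(L\times A)^k\big)\le|A|\dim V
\end{equation}
for all finite $A\subset\Omega$.

Consider the right $\Q L$-module $\cV:=\bigcup_A\ell^2(L\times A)=\ell^2(L)\otimes\Q\Omega$. It is a direct sum of modules induced from the stabilisers in $L$ of points of $\Omega$. These stabilisers are conjugate to subgroups of $H$, so $H_j(L;\cV)=0$ by Shapiro's lemma. Let $U$ be the kernel of $\partial$ on $\ell^2(L\times A)^I$. Each element of $U$ is a boundary in $\cV\otimes_{\Q L}C_*$, and restriction to the right orbits shows that $U\subset B^\Omega$. Moreover, $\partial$ maps $\ell^2(L\times A)^I$ to elements of $J^\Omega$ supported on $L\times A\Sigma$. Applying (\ref{eq:trace}) twice, we obtain
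\[ |I||A|-r|A\Sigma|\le\dim U\le(|I|-r-b)|A|. \]
Thus $r(|A\Sigma|-|A|)\ge b|A|$, and we may take $\eta=b/|I|$.
\end{proof}

Fix a symmetric probability measure on $G$ whose support is finite and generates $G$. For $H\le G$, let $\rho(H\backslash G)$ be the spectral radius of the associated Markov operator on $\ell^2(H\backslash G)$.

\begin{theorem}\label{thm:kesten}
Let $G$ be of type FP and assume that a subgroup of finite index has a tower, as is the case if $G$ is infinite and virtually RFRS. For $0\le m\le d:=\cd G$, the following are equivalent.
\begin{enumerate}
\item $\bt_j(L)=0$ for all subgroups $L\le G$ and all $j>m$.
\item A subgroup of finite index in $G$ maps onto $\Z^{d-m}$ with kernel of dimension $m$.
\item There is $N\lhd G$ such that $G/N$ is amenable and $\cd N\le m$.
\item $\sup\{\rho(H\backslash G):H\le G,\ \cd H\le m\}=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
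Theorem \ref{thm:drop} shows that (1) implies (2). Assume (2), and let $G'$ be the normal core of the subgroup of finite index. Then $N:=[G',G']$ is normal in $G$ and lies in the kernel, and $G/N$ is virtually abelian. This gives (3). By Kesten's theorem, (3) implies (4). If (1) fails, then Proposition \ref{prop:expansion} bounds the isoperimetric constants of the Schreier graphs $H\backslash G$ with $\cd H\le m$ uniformly from below. By the discrete Cheeger inequality, (4) fails.
\end{proof}

For $m=0$, the equivalence of (3) and (4) is the classical criterion. We note two further consequences.

\paragraph{Free-by-abelian groups} A torsion-free group with $\cd\le1$ is free \cite{Dunwoody}. Hence a group as in Theorem \ref{thm:kesten} is virtually free-by-abelian if and only if the $L^2$-Betti numbers of all its subgroups vanish in degrees at least two, and it is then virtually free-by-$\Z^{d-1}$. For $d=2$ this is contained in \cite{Fisher}, which extends \cite{KL}.

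\paragraph{Pressure} Consider a symmetric, topologically transitive $G$-extension of a topological Markov chain with big images and preimages, together with a H\"older continuous, summable and weakly symmetric potential. By \cite{Stadlbauer}, the induced $G/N$-extension has the Gurevi\v{c} pressure of the base exactly when $G/N$ is amenable. So, for $G$ as above, $m(G)$ is the least dimension of a normal subgroup $N$ for which no pressure is lost.

\section{Towers of special cube complexes}

Condition (1) of Theorem \ref{thm:kesten} involves all subgroups and is hard to verify directly. For special cube complexes, we now reduce it to a condition on convex subgroups. We refer to \cite{HW} for the background.

We call a connected cube complex $X$ \emph{special} if it admits a local isometry to the Salvetti complex of a right-angled Artin group. This property passes to covers. The edges of $X$ are then oriented and labelled by generators, and all edges dual to a hyperplane have the same label and compatible orientations. Crossing hyperplanes have \emph{adjacent} labels, that is, distinct labels which commute. A geodesic edge path in the universal cover $\tilde X$ spells a reduced word. A subgroup of $\pi_1X$ is called \emph{convex} if it is the image of $\pi_1Y$ for a local isometry $Y\to X$ with $Y$ compact and connected. Such maps are $\pi_1$-injective, and convex subgroups are undistorted.

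Let $Y$ be compact and special. For a hyperplane $P$ of $Y$, let $\phi_P:\pi_1Y\to\Z$ be the signed number of crossings of $P$, and set $N(Y):=\bigcap_P\ker\phi_P$.

\begin{lemma}\label{lem:box}
$N(Y)$ is the union of an increasing sequence of convex subgroups of $\pi_1Y$.
\end{lemma}

\begin{proof}
Let $\hat Y$ be the cover with fundamental group $N(Y)$, and let $k$ be the number of hyperplanes of $Y$. Counting crossings along paths from a base vertex defines a proper cubical map $f:\hat Y\to\R^k$. It maps each cube isomorphically onto a unit cube, since no hyperplane of $Y$ crosses itself. For an integer $R\geq1$, let $Y_R$ be the component of $f^{-1}([-R,R]^k)$ which contains the base vertex. This is a finite subcomplex. If it contains all edges of a cube at one corner, then it contains the cube. So $Y_R\to Y$ is a local isometry. The complexes $Y_R$ exhaust $\hat Y$, and hence $N(Y)=\bigcup_R\pi_1Y_R$.
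\end{proof}

The next lemma is a variant of Agol's theorem \cite{Agol1} that right-angled Artin groups are virtually RFRS, in which only the characters $\phi_P$ are used.

\begin{lemma}\label{lem:tower}
Let $X$ be compact and special, with infinite fundamental group $G$. Then $G$ has a tower $(G_i,\phi_i)$ such that the corresponding covers $X_i$ satisfy $N(X_l)\le K_i$ for all $i\le l$.
\end{lemma}

\begin{proof}
Set $Y_0:=X$, and let $Y_{k+1}\to Y_k$ be the cover whose fundamental group consists of the loops which cross each hyperplane of $Y_k$ an even number of times. Deck transformations permute hyperplanes, so by induction $\pi_1Y_k$ is normal in $G$.

\smallskip\noindent\textsc{Step 1.} We show that $\bigcap_k\pi_1Y_k$ is trivial. Assume that $g\ne1$ belongs to it. Join the base vertex of $\tilde X$ to its image under $g$ by a geodesic with edges $e_1,\dots,e_s$, dual to hyperplanes $P_1,\dots,P_s$. Partition $\{1,\dots,s\}$ according to the images of the $P_a$ in $Y_k$. These partitions become finer as $k$ grows, so we may fix $k$ such that $k$ and $k+1$ give the same partition. Since $g\in\pi_1Y_{k+1}$, each class has an even number of elements. Choose $a<b$ in the same class with $b-a$ minimal, and let $v$ be the label of $P_a$ and $P_b$. By the choice of $k$, there is $h\in\pi_1Y_{k+1}$ with $hP_a=P_b$.

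Let $x_a$ and $x_b$ be the initial vertices of $e_a$ and $e_b$ for the orientation given by the Salvetti complex. Consider the path which follows the geodesic from $x_a$ to $x_b$ and then runs parallel to $P_b$ from $x_b$ to $hx_a$. All labels on the second part are adjacent to $v$. The path closes up in $Y_{k+1}$, so its image crosses each hyperplane of $Y_k$ an even number of times. If some $e_c$ with $a<c<b$ has a label which is not adjacent to $v$, then by minimality of $b-a$ the image of $P_c$ is crossed exactly once. Otherwise, all letters between $e_a$ and $e_b$ commute with $v$. As the word is reduced, $e_a$ and $e_b$ are then traversed with the same orientation. So exactly one of them lies between $x_a$ and $x_b$, and the image of $P_a$ is crossed exactly once. Both cases are impossible.

\smallskip\noindent\textsc{Step 2.} Pass from $\pi_1Y_k$ to $\pi_1Y_{k+1}$ by imposing the conditions $\phi_P\in2\Z$ one at a time, omitting those which do not change the group. At each step, let $\phi_i$ be the restriction of $\phi_P$, rescaled so as to be onto $\Z$. By Step 1 this defines a tower. For $l\ge i$, the restriction of $\phi_P$ to $G_l$ is the sum of the characters of the hyperplanes of $X_l$ which lie over $P$. Hence $\phi_i$ vanishes on $N(X_l)$.
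\end{proof}

\begin{theorem}\label{thm:special}
Let $X$ be a compact special cube complex with infinite fundamental group $G$, and let $0\le m\le d:=\cd G$. Assume that $\bt_j(L)=0$ for all $j>m$ and all convex subgroups $L$ of infinite index. Then there are a finite cover $Y$ of $X$ and an epimorphism $\pi_1Y\to\Z^{d-m}$ whose kernel contains $N(Y)$ and has dimension $m$. In particular, $\bt_j(L)=0$ for all $j>m$ and all subgroups $L\le G$.
\end{theorem}

\begin{proof}
The group $G$ is of type FP, since $X$ is a finite aspherical complex. Take the tower of Lemma \ref{lem:tower}. The group $N(X_l)$ lies in $K_l$ and so has infinite index. By Lemma \ref{lem:box}, it is an increasing union of convex subgroups of infinite index. Homology with coefficients in $\cD(G)$ commutes with such unions, so $\bt_j(N(X_l))=0$ for $j>m$. Furthermore, $N(X_l)\le B_l\le G_l$, and $G_l/N(X_l)$ is free abelian of finite rank. Lemma \ref{lem:up} therefore gives $\bt_j(B_l)=0$ for $j>m$. Now apply Theorem \ref{thm:drop}, and Theorem \ref{thm:kesten} for the last assertion.
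\end{proof}

\section{An application to hyperbolic geometry}

A Kleinian group $\Gamma$ is a discrete group of isometries of $\H^n$, and its exponent of convergence $\delta(\Gamma)$ is the abscissa of convergence of $\sum_{g\in\Gamma}e^{-s\,d(o,go)}$. It is convex cocompact if it acts cocompactly on the convex hull of its limit set. In that case $\delta(\Gamma)$ is the Hausdorff dimension of the limit set \cite{Sullivan79}. To verify the hypothesis of Theorem \ref{thm:special}, we contract the convex hull towards a limit point. This method goes back to Gromov and Pansu, and a statement for general hyperbolic groups can be found in \cite{Bourdon}. We include the short argument.

\begin{proposition}\label{prop:vanishing}
If $\Gamma$ is a torsion-free convex cocompact Kleinian group and $2(j-1)>\delta(\Gamma)$, then $\bt_j(\Gamma)=0$.
\end{proposition}

\begin{proof}
We may assume that $\Gamma$ is infinite. As it has a finite classifying space, it suffices to show that $H^j(\Gamma;\ell^2\Gamma)=0$. A class in this group is represented by a cocycle $c:\Gamma^{j+1}\to\R$ such that $g\mapsto c(gg_0,\dots,gg_j)$ is square summable for each $(g_0,\dots,g_j)$.

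Let $Z$ be the open $1$-neighbourhood of the convex hull of the limit set, and fix $o\in Z$. Choose $\chi\in C_c^\infty(\H^n)$ whose translates $\chi_g$ add up to $1$ on $Z$. Then
\[ \omega:=\sum_{g_0,\dots,g_j}c(g_0,\dots,g_j)\,\chi_{g_0}\,d\chi_{g_1}\wedge\dots\wedge d\chi_{g_j} \]
is a closed form on $Z$. For each $R$, the function $\theta_R(g):=\sup\{|\omega(z)|:z\in Z,\ d(z,go)\le R\}$ is in $\ell^2\Gamma$. Let $c'(g_0,\dots,g_j)$ be the integral of $\omega$ over the geodesic simplex $[g_0o,\dots,g_jo]\subset Z$. By Stokes' theorem, $c\mapsto c'$ is induced by a chain map of the homogeneous bar resolution which preserves the augmentation. So $c'$ is cohomologous to $c$.

We use the upper half space model with a limit point at $\infty$. For $t\ge0$, the map $F_t(x,y)=(x,e^ty)$ sends $Z$ into $Z$ and moves each point by the distance $t$. It is the flow of the vertical unit vector field $\xi$, and it contracts horizontal vectors by $e^{-t}$. As $j\ge2$, the forms $F_t^*\omega$ tend to zero uniformly. By Cartan's formula, $c'$ is therefore the coboundary of $-\int_0^\infty b_t\,dt$, where
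\[ b_t(g_1,\dots,g_j):=\int_{[g_1o,\dots,g_jo]}F_t^*(\iota_\xi\omega). \]
It remains to estimate $b_t$. By cocompactness, there are $D>0$ and maps $\gamma_t:\Gamma\to\Gamma$ with $d(\gamma_t(g)o,F_t(go))\le D$. For fixed $(g_1,\dots,g_j)$, there are then $C$ and $R$, independent of $g$ and $t$, such that
\[ |b_t(gg_1,\dots,gg_j)|\le Ce^{-(j-1)t}\,\theta_R(\gamma_t(g)). \]
Choose $s$ with $\delta(\Gamma)<s<2(j-1)$. Since $d(go,\gamma_t(g)o)\le t+D$, the fibres of $\gamma_t$ have $O(e^{st})$ elements. Hence the $\ell^2$-norm of $g\mapsto b_t(gg_1,\dots,gg_j)$ is $O(e^{(s/2-j+1)t})$, which is integrable in $t$.
\end{proof}

A group is called \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex.

\begin{theorem}\label{thm:kleinian}
Let $G$ be a non-elementary, cubulated, convex cocompact Kleinian group. Set $d:=\cd G$ and $m:=\min\{d,\lceil\delta(G)/2\rceil\}$. Then a subgroup of finite index in $G$ maps onto $\Z^{d-m}$ with a kernel $N$ such that
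\[ \cd N=m \quad\hbox{and}\quad \delta(N)=\delta(G). \]
The group $N$ contains convex cocompact subgroups whose exponents tend to $\delta(G)$. Furthermore, $\bt_j(L)=0$ for all $j>m$ and all subgroups $L\le G$, whether geometrically finite or not.
\end{theorem}

\begin{proof}
The group $G$ is word hyperbolic. By Agol's theorem \cite{Agol2} and \cite{HW}, we may pass to a subgroup of finite index and assume that $G=\pi_1X$ with $X$ compact and special. A convex subgroup $L$ is undistorted and hence convex cocompact. If $L$ is non-trivial and of infinite index, then it is of divergence type and its limit set is a proper subset of that of $G$. This implies $\delta(L)<\delta(G)$ by \cite[Proposition 2]{DOP}. For $j>\lceil\delta(G)/2\rceil$ we thus have $2(j-1)\ge\delta(G)>\delta(L)$, and $\bt_j(L)=0$ by Proposition \ref{prop:vanishing}. For $j>d$ the same holds trivially.

So Theorem \ref{thm:special} applies. It gives the last assertion, as well as a finite cover $Y$ and a kernel $N\ge N(Y)$ of dimension $m$. Since $\pi_1Y/N(Y)$ is abelian, the amenability criterion \cite{Roblin,CDS} gives $\delta(N(Y))=\delta(N)=\delta(G)$. Finally, the exponent of a non-elementary Kleinian group is the supremum of the exponents of its finitely generated subgroups \cite{Sullivan79}. Hence the exponents of the convex subgroups in Lemma \ref{lem:box} tend to $\delta(G)$.
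\end{proof}

As in the proof of Theorem \ref{thm:kesten}, $N$ contains a normal subgroup of $G$ with virtually abelian quotient. This subgroup has exponent $\delta(G)$ and dimension at most $\lceil\delta(G)/2\rceil$, as stated in the introduction.

Recall that an arithmetic lattice is \emph{of simplest type} if it is defined by a quadratic form over a totally real number field. Cocompact lattices of this kind exist for all $n\ge2$, and they are cubulated \cite{BHW,HW2}.

\begin{theorem}\label{thm:lattice}
Let $M=\H^n/G$ be a closed arithmetic hyperbolic manifold of simplest type.
\begin{enumerate}
\item A finite cover of $M$ has a $\Z^{\lceil n/2\rceil}$-cover $\H^n/N$ with $\cd N=\lfloor n/2\rfloor$ and $\delta(N)=n-1$.
\item There is $\epsilon>0$ such that $\delta(H)\le n-1-\epsilon$ for all $H\le G$ with $\cd H<\lfloor n/2\rfloor$.
\item There are convex cocompact subgroups of $G$ of dimension $\lfloor n/2\rfloor$ whose limit sets have Hausdorff dimension arbitrarily close to $n-1$.
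\end{enumerate}
\end{theorem}

\begin{proof}
Set $k:=\lfloor n/2\rfloor=\lceil(n-1)/2\rceil$. Part (1) is Theorem \ref{thm:kleinian} with $d=n$ and $\delta(G)=n-1$.

For (2), restrict the quadratic form to a rational subspace of signature $(2k,1)$. Its stabiliser $L\le G$ is the fundamental group of a closed hyperbolic $2k$-manifold, so $\bt_k(L)>0$ (see \cite[Chapter 1]{Lueck}). Let $\Sigma$ be given by Proposition \ref{prop:expansion} and let $\cd H<k$. For $f\in C_c^\infty(\H^n/H)$, let $\bar f(Hg)$ be the mean of the lift of $f$ over $gF$, where $F$ is a compact fundamental polyhedron of $G$. We apply the Poincar\'e inequality on a ball containing $F$ and its $\Sigma$-translates, and the discrete Cheeger inequality on $H\backslash G$. With constants independent of $H$, this gives
\[ \|f\|_2^2\ll\|\bar f\|_2^2+\|\nabla f\|_2^2\ll\sum_{s\in\Sigma}\|\bar f-\bar f(\cdot\,s)\|_2^2+\|\nabla f\|_2^2\ll\|\nabla f\|_2^2 . \]
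So the bottom $\lambda_0$ of the spectrum of the Laplacian on $\H^n/H$ is uniformly positive. Since $\lambda_0=\delta(H)(n-1-\delta(H))$ whenever $\delta(H)\ge(n-1)/2$ (see \cite{Sullivan87}), part (2) follows.

The convex cocompact subgroups given by Theorem \ref{thm:kleinian} have dimension at most $k$, and by (2) it eventually equals $k$. This proves (3).
\end{proof}

We close with two consequences of Theorem \ref{thm:lattice}.

\paragraph{Generic vanishing} Assume that $M$ is orientable, let $M'$ be the finite cover in part (1), and set $r=\lceil n/2\rceil$. Let $V$ be any finite-dimensional complex representation of $\pi_1M'$. Then $H_j(M';V\otimes\C[\Z^r])=H_j(N;V)=0$ for $j>n/2$. This homology is computed by a finite complex of finitely generated free $\C[\Z^r]$-modules, and the ranks of the differentials are preserved under evaluation at a generic $\chi\in\Hom(\Z^r,\C^*)$. Applying this to $V$ and to its dual, and using Poincar\'e duality, we obtain
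\[ H_j(M';V\otimes\chi)=0\quad\hbox{for all } j\neq n/2 \]
and all $\chi$ outside a proper subvariety depending on $V$. So a single finite cover satisfies, for all local systems, the analogue of the generic vanishing theorem of Green and Lazarsfeld \cite{GL}.

\paragraph{Limit sets in $S^3$} Our results concern the dimension over $\Q$, and we do not know whether Theorem \ref{thm:lattice} holds over $\Z$ in general. For $n=4$, part (3) does. Let $\Gamma$ be one of the groups obtained there and $\Lambda\subset S^3$ its limit set. By \cite{BM}, $H^{j+1}(\Gamma;R\Gamma)\cong\check H^j(\Lambda;R)$ for $j\geq 1$ and $R=\Z,\Q$, and the topological dimension of $\Lambda$ is $\cd_\Z\Gamma-1$. As $\cd\Gamma=2$, the rational \v{C}ech cohomology of $\Lambda$ vanishes in degrees $2$ and $3$. By Alexander duality, the integral cohomology in these degrees is free abelian, so it vanishes as well. Hence $\cd_\Z\Gamma=2$. There are therefore convex cocompact groups in $\H^4$ whose limit sets have topological dimension one and Hausdorff dimension arbitrarily close to three. By \cite{Bowen}, this is impossible for limit sets of topological dimension zero.

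\end{document}
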